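\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fb}{\mathfrak{b}}
\begin{document}

\begin{center}
{\Large \bf Seshadri constants of projective manifolds\\[2pt]
of Picard number one and large degree}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $L$ be an ample line bundle on a complex projective manifold $X$
of dimension $n$. When $X$ has Picard number 1, we show that the
Seshadri constant of $L$ at a very general point grows at least like
a power of the degree $L^n$. In particular, the lower bound 1
conjectured by Ein, K\"uchle and Lazarsfeld holds once
$L^n>n^{n^2}$. We also bound $L^n$ in terms of $n$ and the degree of
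any covering family of curves, of arbitrary genus. For any Picard
number, a small Seshadri constant forces an almost holomorphic
fibration with fibers of bounded degree. The proofs combine
differentiation in the parameter direction with subadjunction.
\end{abstract}

\section{Introduction}

Let $L$ be an ample line bundle on a projective manifold $X$ of
dimension $n\geq 2$. Write $\eps(L)$ for its Seshadri constant at a
very general point $x$, the infimum of $(L\cdot C)/\mult_xC$ over the
curves $C$ through $x$. One always has $\eps(L)\leq\sqrt[n]{L^n}$.
Steffens found a situation where this is nearly an equality.

\medskip
{\bf Theorem 1 ([St, Proposition 1])} {\it Let $X$ be a smooth
projective surface of Picard number 1 with ample generator $L$. Then
$\eps(L)\geq\lfloor\sqrt{L^2}\rfloor$.}

\medskip
In higher dimensions, Ein, K\"uchle and Lazarsfeld [EKL] conjectured
that $\eps(L)\geq1$ and proved that $\eps(L)\geq 1/n$. The
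improvements in [Na2] and [Ba] are still of order $1/n$, however
large the degree is. Products with a curve show that $\eps(L)$ need
not grow with the degree, and the problem of understanding when it
falls far below its upper bound is raised in [AI], following [Na1].
Three forms of this problem are the following.

\medskip
{\bf Question 1} For $n$-dimensional manifolds of Picard number 1,
does $\eps(L)$ tend to infinity with $L^n$? Is the conjecture of
[EKL] true for them in large degree?

\smallskip
{\bf Question 2} If a manifold of Picard number 1 is covered by
curves of degree $d$, is its degree bounded in terms of $n$ and $d$?

\smallskip
{\bf Question 3} For arbitrary Picard number, is a small value of
$\eps(L)$ always caused by a fibration whose general fibers are
disjoint and of bounded degree?

\medskip
Hwang and Keum [HK] showed that a small Seshadri constant gives rise
to a foliation with algebraic leaves. Similarly, a variety in a
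projective space has degree at most $(nd)^n$ unless its curves of
degree $d$ through general points lie in the leaves of such a
foliation of rank $<n$ ([Hw, Proposition 8]). These leaves are the
fibers of a rational map, which the Picard number does not exclude.
The difficulty lies in the indeterminacy locus of this map. On a
surface the Hodge index theorem disposes of it ([Na1], [HK]). A
general member of a covering family of rational curves avoids it, and
this settles Question 2 for rational curves ([Nd], [Ca], [KMM]).
Curves of higher genus cannot in general be moved away from it. When
$K_X\sim_{\Q}0$, Hu, Liu and Shen obtain a rational map whose fibers
are not of general type ([HLS, Lemma 3.2]).

We answer all three questions affirmatively, with no hypothesis on
the genus or on $K_X$.

\medskip
{\bf Theorem 2} {\it Let $L$ be an ample line bundle on a projective
manifold of dimension $n$ and Picard number 1. If $L^n>n^{n^2}$, then
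$$\eps(L)\;\geq\;\left(\frac{L^n}{n^{n^2}}\right)^{4/(n+1)^2}>\;1.$$
If $n=3$, then $\eps(L)\geq\sqrt[3]{L^3/108}$ in every degree.}

\medskip
The conjecture of [EKL] is not proved here for $L^n\leq n^{n^2}$.
For $n\geq4$ we do not know whether the exponent $4/(n+1)^2$ can be
raised to $1/n$. For Question 2 we get the optimal exponent, under a
hypothesis which is automatic in Picard number 1.

\medskip
{\bf Theorem 3} {\it Let $C$ be a member of a covering family of
curves on a projective manifold $X$ of dimension $n$. Assume that
$M\cdot C>0$ for every mobile divisor $M$. Then every big line bundle
$L$ on $X$ satisfies
$$\vol(L)\;\leq\;\bigl(n(n-1)\,L\cdot C\bigr)^n.$$}

The hypothesis is necessary. If $M\cdot C=0$ and $A$ is ample, then
$\vol(A+jM)$ tends to infinity with $j$, while $(A+jM)\cdot C$ stays
constant.

\medskip
{\bf Corollary 1} {\it Let $X$ be a projective manifold of dimension
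$n$ and Picard number 1.

(i) If $L$ is ample and $L^n>n^{n^2}(2n)^{(n+1)^2/4}$, then $|K_X+L|$
maps $X$ birationally onto its image.

(ii) If $K_X$ is ample and $X$ has a covering family of curves of
geometric genus $g$, then $K_X^n\leq(2n(n-1)(g-1))^n$. For fixed $n$
and $g$, these manifolds form a bounded family.}

\medskip
Part (ii) is the counterpart in higher genus of the boundedness of
Fano manifolds of Picard number 1. Here is the answer to Question 3.

\medskip
{\bf Theorem 4} {\it Let $L$ be an ample line bundle on a projective
manifold $X$ of dimension $n$ and let $d\geq\max\{1,\eps(L)\}$. Then
$X$ has an almost holomorphic fibration whose general fiber $G$ has
dimension $r\geq 1$ and satisfies
$$L^r\cdot G\;\leq\;\bigl(2\,(n+1)!\;d\bigr)^{2^{r-1}}.$$
The fiber through a very general point $x$ contains every curve
$C\ni x$ with $L\cdot C\leq d\,\mult_xC$.}

\medskip
The case $G=X$ is allowed, and then the theorem bounds $L^n$. Two
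examples show the limits of these statements.

\medskip
{\bf Example 1} The cone over the $k$-th Veronese embedding of
${\bf P}_{n-1}$ has Picard number 1 and degree $k^{n-1}$, and it is
covered by lines. So Theorems 2 and 3 fail if a single quotient
singularity is permitted.

\medskip
{\bf Example 2} Let $f_1=f_2=1,f_3=2,\ldots$ be the Fibonacci numbers
and put $v_j=(f_{j+1},f_j)$. The vectors
$(1,0),(0,1),(-1,-1),v_1,\ldots,v_k$ define a smooth toric surface
$S$, obtained from ${\bf P}_2$ by $k$ blow-ups. Put $d=12f_{k+1}$.
Let $P$ be the lattice polygon with these inner normals whose edges
normal to $v_1,\ldots,v_k$ have lattice length 1 and whose other
edges lie on $u_1=0$, $u_2=0$ and $u_1+u_2=d$. Let $b(u)$ be the
lattice distance from the edge normal to $v_k$. The polytope
$$\{(u,t)\,:\,u\in P,\ 0\leq t\leq b(u)\}$$
defines a smooth toric threefold $X$ with an ample line bundle $L$.
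The $k$ short edges of $P$ lie in $u_1+u_2<d/4$. Hence
$b\geq f_kd/4\geq d^2/96$ where $u_1+u_2\geq d/2$, and
$L^3=6\int_Pb>d^4/50$. The character corresponding to $t$ defines a
pencil of copies of $S$ with a common curve. In each copy, the
pull-backs of general lines have degree $d$. So $\eps(L)\leq d$, and
the fibration in Theorem 4 must have $G=X$. Thus the exponent
$2^{r-1}$ cannot be replaced by $r$, and it is optimal for $r=3$.

\medskip
The proofs go as follows. If the degree is large, there are divisors
of high multiplicity at a very general point. In Section 2 we
differentiate them, as in [EKL], to find a subvariety cut out by
divisors of high multiplicity along it. In Section 3 we see that the
smallest such subvarieties $G$ are the fibers of a rational map, and
that they contain all covering subvarieties of low degree. The new
step is in Section 4. Subadjunction shows that the canonical class of
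the normalization of $G$ exceeds $K_X$ by at most a small multiple of
$L$. Because $X$ is smooth, this excess is an effective divisor which
is not small at any point over the indeterminacy locus. Hence a
covering subvariety of low degree cannot meet that locus. Theorems 2
and 3 follow in Section 5, and Theorem 4 in Section 6. The use of
subadjunction on a covering family of log canonical centers goes back
to work on boundedness, such as [Mc] and [HMX].

\bigskip
{\bf Notation and Conventions}

\medskip
1. The ground field is $\mathbb C$. Throughout, $X$ is a smooth
irreducible projective variety of dimension $n\geq2$ and $L$ is a big
line bundle on $X$. Subvarieties, including curves, are irreducible
and reduced. A very general point is one outside a suitable countable
union of proper closed subsets.

2. For a section or a cycle, $\mult_V$ is its multiplicity at a
general point of the subvariety $V$. For a space of sections $U$,
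$\Bs(U)$ is the set of their common zeros.

3. A family of subvarieties is the universal family over an
irreducible locally closed subset of the Hilbert scheme whose points
represent subvarieties. It is covering if the union of its members is
dense. If the members of countably many families pass through all
very general points, then one of the families is covering.

4. A mobile divisor is a non-zero member of a linear system without
fixed components.

5. A fibration is a dominant rational map $\pi:X\dashrightarrow Z$ to
a projective variety with irreducible general fiber. By a fiber we
mean its closure in $X$. The fibration is almost holomorphic if a
general fiber is disjoint from the indeterminacy locus.

\section{Base loci at a very general point}

{\bf Definition 1} For $x\in X$ and a real number $u\geq0$, let
$B_u(x)$ be the common zero set of all $\sigma\in H^0(X,kL)$,
$k\geq1$, with $\mult_x\sigma>ku$. For very general $x$ and
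$0\leq i\leq n$, put
$$\lambda_i:=\inf\{u\geq0\,:\,\dim_xB_u(x)\geq i\}.$$

Thus $0=\lambda_0\leq\lambda_1\leq\cdots\leq\lambda_n$, and
$\lambda_n$ is the supremum of $(\mult_x\sigma)/k$ over all non-zero
$\sigma\in H^0(X,kL)$. Finitely many sections suffice to cut out
$B_u(x)$, and after taking powers they have the same $k$. In
particular $B_{u'}(x)=B_u(x)$ for $u'$ slightly larger than $u$, so
the infimum is attained. The numbers $\lambda_n,\ldots,\lambda_1$ are
the successive minima $\epsilon_1(L),\ldots,\epsilon_n(L)$ of Ambro
and Ito, from whom we quote the following.

\medskip
{\bf Proposition 1 ([AI, Introduction and Theorem 0.3])} {\it The
$\lambda_i$ do not depend on the very general point $x$. They satisfy
$$\vol(L)\leq\lambda_n^n\qquad\mbox{and}\qquad
\vol(L)\leq n!\,\lambda_1\cdots\lambda_n.$$
If $L$ is ample, then $\lambda_1=\eps(L)$.}

\medskip
Next is the differentiation argument of [EKL], in the form used in
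[Na2] and [AI].

\medskip
{\bf Proposition 2} {\it Let $x$ be very general and let $V$ be a
subvariety with $x\in V\subset B_u(x)$. Then every
$\sigma\in H^0(X,kL)$ satisfies $\mult_V\sigma\geq\mult_x\sigma-ku$.}

\medskip
{\it Proof}. Approximating $u$ from above, we may assume that it is
rational. For each $k$ and $m$, the spaces
$$U_{k,m}(t)=\{\sigma\in H^0(X,kL)\,:\,\mult_t\sigma\geq m\}$$
form a vector bundle as $t$ varies in a dense open subset of $X$.
Take the closures of the relative base loci of these bundles and
intersect them over all $m>ku$. This gives a closed set
${\cal B}\subset X\times X$ whose fiber over a very general point $t$
of the second factor is $B_u(t)$. Choose a component ${\cal V}$ of
${\cal B}$ containing $V\times\{x\}$. It contains $(x,x)$ and $x$ is
very general, so it contains the diagonal. Hence it dominates both
factors.

Let $\sigma\neq0$ and $m=\mult_x\sigma$. Over a neighborhood $T$ of
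$x$ with \'etale coordinates, extend $\sigma$ to a section
$\tilde\sigma(y,t)$ on $X\times T$ with
$\tilde\sigma(\cdot,t)\in U_{k,m}(t)$. It has multiplicity $\geq m$
along the diagonal. Therefore
$\partial_t^\alpha\tilde\sigma(\cdot,t)\in U_{k,m-|\alpha|}(t)$, and
$\partial_t^\alpha\tilde\sigma$ vanishes on ${\cal V}$ whenever
$|\alpha|<m-ku$. Since ${\cal V}$ dominates the first factor, the
$t$-directions span the normal space of ${\cal V}$ at a general
point. It follows that $\mult_{\cal V}\tilde\sigma\geq m-ku$. By
semicontinuity this bound holds at each point of $V\times\{x\}$, and
restricting to $X\times\{x\}$ does not lower multiplicities. $\Box$

\medskip
{\bf Definition 2} Let $\delta>0$. A subvariety $V\subsetneq X$ is
$\delta$-isolated if, for some $k\geq1$, there is a subspace
$U\subset H^0(X,kL)$ such that $V$ is a component of $\Bs(U)$ and
$\mult_V\sigma>k\delta$ for all $\sigma\in U$.

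\medskip
{\bf Proposition 3} {\it Suppose that $\lambda_r<\lambda_{r+1}$,
where $0\leq r<n$. Then through a very general point $x$ there is a
subvariety $V$ of dimension $r$ which is $\delta$-isolated for all
$0<\delta<\lambda_{r+1}-\lambda_r$. If $L$ is ample, it satisfies
$$(L^r\cdot V)\prod_{i>r}(\lambda_i-\lambda_r)\;\leq\;L^n.$$}

{\it Proof}. For $\lambda_r\leq u<\lambda_{r+1}$ we have
$\dim_xB_u(x)=r$. Let $V$ be an $r$-dimensional component of
$B_{\lambda_r}(x)$ through $x$. It remains a component of $B_u(x)$
for $u=\lambda_r+\delta$. By Proposition 2, the sections of $kL$
cutting out this $B_u(x)$ have multiplicity $>k\delta$ along $V$. So
$V$ is $\delta$-isolated.

Now let $L$ be ample and choose $u_i\in(\lambda_r,\lambda_i)$ for
$i>r$. We construct effective $\Q$-cycles
$\Gamma_n=X,\Gamma_{n-1},\ldots,\Gamma_r$, with $\dim\Gamma_i=i$, all
of whose components contain $V$. As $\dim_xB_{u_i}(x)<i$, there is an
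effective $D_i\sim_{\Q}L$ with $\mult_xD_i>u_i$ which contains no
component of $\Gamma_i$. Let $\Gamma_{i-1}$ be the part of
$D_i\cdot\Gamma_i$ formed by the components containing $V$. Its
$L$-degree is at most that of $\Gamma_i$. By Proposition 2 and
[Fu, Corollary 12.4],
$$\mult_V\Gamma_{i-1}\geq\mult_VD_i\cdot\mult_V\Gamma_i
\geq(u_i-\lambda_r)\mult_V\Gamma_i.$$
Thus $(L^r\cdot V)\prod_{i>r}(u_i-\lambda_r)\leq L^r\cdot\Gamma_r\leq
L^n$. Let each $u_i$ tend to $\lambda_i$. $\Box$

\medskip
We will also need a standard count of sections along a covering
family.

\medskip
{\bf Proposition 4} {\it If $L$ is ample and $F$ is a member of a
covering family of $q$-dimensional subvarieties, then
$L^n\leq\binom nq(L^q\cdot F)\,\lambda_n^{n-q}$.}

\medskip
{\it Proof}. Pass to a covering subfamily with $(n-q)$-dimensional
base and desingularize its total space. The result is generically
finite over $X$. A very general fiber $\tilde F$ is smooth and
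projective, with trivial normal bundle. It has a point at which the
map to $X$ is \'etale and whose image is very general. So a non-zero
section of $kL$ vanishes along $\tilde F$ to order at most
$k\lambda_n$. Filtering by this order gives
$$h^0(X,kL)\leq h^0(\tilde F,kL)
\binom{\lfloor k\lambda_n\rfloor+n-q}{n-q}.$$
Compare the leading terms as $k\to\infty$. $\Box$

\section{Fibration by isolated subvarieties}

Fix $\delta>0$. For integers $k\geq1$ and $m>k\delta$ and a
subvariety $V\subsetneq X$, let $U_V\subset H^0(X,kL)$ be the space
of sections with multiplicity $\geq m$ along $V$. Stratify the
Hilbert scheme so that, on each stratum, the $U_V$ form a vector
bundle and the constructible condition that $V$ is a component of
$\Bs(U_V)$ holds everywhere or nowhere. Call the strata on which it
holds, for all $k$ and $m$, the $\delta$-families. They are countable
in number, and their members are exactly the $\delta$-isolated
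subvarieties. The arguments of this section are close to those of
[HK] and [HLS, Lemma 3.2].

\medskip
{\bf Proposition 5} {\it Consider a covering $\delta$-family of
$r$-dimensional subvarieties.

(i) A general point $x\in X$ lies on a member $V$ such that
$\Bs(U_V)=V$ near $x$. In particular, $\lambda_{r+1}>\delta$.

(ii) If no covering $\delta$-family has members of smaller dimension,
then the general members are the general fibers of a fibration
$\pi:X\dashrightarrow Z$.}

\medskip
{\it Proof}. Let ${\cal V}\subset X\times T$ be the total space, with
members $V_t$ and spaces $U_t=U_{V_t}$. It is a component of the
relative base locus of the $U_t$. Let ${\cal V}^o\subset{\cal V}$ be
the complement of the other components. It dominates $X$, and
$\Bs(U_t)=V_t$ near $x$ for $(x,t)\in{\cal V}^o$. Since
$B_\delta(x)\subset\Bs(U_t)$, we get $\dim_xB_\delta(x)\leq r$. This
proves (i).

Suppose that ${\cal V}^o\to X$ is not birational. Then over a general
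$x$ there are two distinct points $(x,t)$ and $(x,t')$. Near $x$, the
base locus of $U_t+U_{t'}$ is $V_t\cap V_{t'}$, and all its sections
have multiplicity $\geq m$ along this intersection. So a component of
$V_t\cap V_{t'}$ through $x$ is $\delta$-isolated and has dimension
$<r$. By countability, there is a covering $\delta$-family with
members of dimension $<r$. Under the hypothesis of (ii), the map
${\cal V}\to X$ is therefore birational, and the projection to the
closure $Z$ of $T$ gives $\pi$. $\Box$

\medskip
{\bf Proposition 6} {\it In the situation of Proposition 5 (ii), let
$G$ be the fiber through a very general point $x$. Let $F\ni x$ be a
subvariety of dimension $q\geq1$ not contained in $G$. If $q=1$, then
$L\cdot F>\delta\mult_xF$. If $L$ is ample, then
$L^q\cdot F>\delta\,\eps(L)^{q-1}\mult_xF$.}

\medskip
{\it Proof}. Since $\Bs(U_G)=G$ near $x$, some section in $U_G$ has a
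divisor $D$ which does not contain $F$. We have $\mult_xD>k\delta$.
If $q=1$, use $D\cdot F\geq\mult_xD\cdot\mult_xF$. If $L$ is ample,
let $\beta$ be the blow-up of $x$, with exceptional divisor $E_x$ and
strict transforms $\tilde D$ and $\tilde F$. The class
$\beta^*L-\eps(L)E_x$ is nef, so
$$0\leq(\beta^*L-\eps(L)E_x)^{q-1}\cdot\tilde D\cdot\tilde F
=k\,L^q\cdot F-\eps(L)^{q-1}\mult_xD\cdot\mult_xF.\quad\Box$$

\section{Subvarieties meeting the indeterminacy locus}

We use Kawamata's subadjunction theorem [Ka] in the following form.
See [Ji, Proposition 5.1]; it also follows from [HMX, Theorem 4.2] by
the usual tie-breaking.

\medskip
{\bf Proposition 7} {\it Let $\Delta$ be an effective $\Q$-divisor on
$X$. Suppose that $(X,\Delta)$ is log canonical at the generic point
of a subvariety $G$ and that $G$ is a log canonical center. Let
$\nu:W\to G$ be the normalization and let $A$ be an ample
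$\Q$-divisor on $X$. Then $\nu^*(K_X+\Delta+A)\sim_{\Q}K_W+\Theta$
for an effective $\Q$-divisor $\Theta$ on $W$.}

\medskip
The next lemma is the well-known fact that a divisor of multiplicity
at most 1 on a manifold has canonical singularities. We include a
proof.

\medskip
{\bf Lemma 1} {\it Let $e:Y\to X$ be a projective birational morphism
with $Y$ normal. Let $Q$ be an exceptional prime divisor and let $a$
be its coefficient in $K_Y-e^*K_X$. If $h\neq0$ is a regular function
near a point $b\in e(Q)$, then $\ord_Qh\leq a\,\mult_bh$.}

\medskip
{\it Proof}. Take \'etale coordinates $x_i$ at $b$, and $y_j$ at a
general point of $Q=\{y_1=0\}$. Let $J$ be the matrix over
${\cal O}_{Y,Q}$ expressing the $dx_i$ in terms of
$dy_1/y_1,dy_2,\ldots,dy_n$. Its determinant has order $a+1$, and its
rank modulo $y_1$ is $\dim e(Q)\leq n-2$. So at least two of its
elementary divisors are non-units, and each has order $\leq a$. Hence
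$y_1^a\,\partial/\partial x_i$ is an ${\cal O}_{Y,Q}$-linear
combination of $y_1\partial/\partial y_1$ and the
$\partial/\partial y_j$, $j\geq2$. Thus $\partial/\partial x_i$
lowers $\ord_Q$ by at most $a$. Some derivative of $h$ of order
$\mult_bh$ is a unit at $b$, and the lemma follows. $\Box$

\medskip
All three theorems rest on the following estimate.

\medskip
{\bf Proposition 8} {\it Let $\pi:X\dashrightarrow Z$ be a fibration
with indeterminacy locus $I$. Suppose that a general fiber $G$ is
$\delta$-isolated, of codimension $s$ with $1\leq s\leq n-1$. Then
$G$ has a dense open subset $G^o$ with the following property. Let
$F\subset G$ be a subvariety of dimension $q\geq1$ which meets both
$G^o$ and $I$. If $q=1$ or $L$ is ample, then
$$L^q\cdot F>\frac{\delta}{s}.$$}

{\it Proof}. Let $\nu:W\to G$ be the normalization. We compute $K_W$
in two ways.

Let $U\subset H^0(X,kL)$ be as in Definition 2, and let $D$ be the
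sum of the divisors of $n+1$ general elements of $U$. Let $\gamma$ be
the log canonical threshold of $D$ at the generic point of $G$. From
$\gamma\leq s/\mult_GD$ we get $\gamma<1$ and
$\gamma(n+1)k<s/\delta$. By Bertini's theorem, $D$ is a simple normal
crossing divisor outside $\Bs(U)$, so $(X,\gamma D)$ is klt there. As
$G$ is a component of $\Bs(U)$, it is a log canonical center of
$(X,\gamma D)$. Fix a decomposition $L\sim_{\Q}A_0+D_0$ with $A_0$
ample and $D_0$ effective. A general fiber does not lie in the
support of $D_0$. Proposition 7, with a small multiple of $A_0$ as
$A$, then gives a rational number $\eta$ and a $\Q$-divisor $\Theta$
such that
\begin{equation}\label{sub}
\nu^*(K_X+\eta L)\sim_{\Q}K_W+\Theta,\qquad\Theta\geq0,\qquad
0<\eta<\frac{s}{\delta}.
\end{equation}

Next, embed $Z$ in a projective space. Then $\pi$ is defined by a
linear system without fixed components, whose base ideal $\fb$ has
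zero set $I$. Let $e:Y\to X$ be the normalized blow-up of $\fb$, that
is, the normalization of the graph of $\pi$. Write
$$\fb\,{\cal O}_Y={\cal O}_Y(-E),\qquad K_Y=e^*K_X+R,$$
where $R$ is an effective exceptional Weil divisor. The Cartier
divisor $E$ has support $e^{-1}(I)$, so it is exceptional too. A
general fiber of $Y\to Z$ is normal and irreducible, and $e$ maps it
finitely and birationally onto $G$. So we may identify it with $W$.
It meets the singular locus of $Y$ in codimension $\geq2$, and away
from that locus it is smooth with trivial normal bundle. Thus $R$
restricts to an effective Weil divisor $R_W$, and
$K_W\sim\nu^*K_X+R_W$. By (\ref{sub}), for a suitable integer $m>0$
there is a section
$$\sigma\in H^0(W,m\eta\,\nu^*L),\qquad
\operatorname{div}(\sigma)=m(R_W+\Theta)\geq mR_W.$$
Let $G^o$ be the complement in $G$ of $I$ and of the image of
$\operatorname{div}(\sigma)$.

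Given $F$, let $F'$ be the normalization of its strict transform in
$W$. The map $F'\to F$ is finite and birational, and $\sigma$ does
not vanish identically on $F'$. Since $F$ meets $I$ without lying in
it, $E$ pulls back to a non-zero effective Cartier divisor on $F'$.
Let $P$ be one of its prime components. We claim that
\begin{equation}\label{ord}
\ord_P(\sigma|_{F'})\geq m.
\end{equation}
Note that $P$ may map into the singular locus of $W$, where $R_W$
need not be $\Q$-Cartier. So we compare $R_W$ with $E$. Let
$\mu\geq1$ be the order of $\fb$ in the local ring of $X$ at the
generic point of the image of $P$. Then
$$\ord_P(E|_{F'})\geq\mu.$$
That generic point lies in the open set $X_\mu\subset X$ where $\fb$
has order $\leq\mu$. By Lemma 1, $E\leq\mu R$ over $X_\mu$. Hence the
Cartier divisor $\mu\operatorname{div}(\sigma)-mE|_W$ has
non-negative coefficients over $X_\mu$. As $W$ is normal, its local
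equations there are regular functions. Pulling them back to $F'$, we
find
$$\mu\,\ord_P(\sigma|_{F'})\geq m\,\ord_P(E|_{F'})\geq m\mu,$$
which is (\ref{ord}).

Finally, $L^{q-1}\cdot P$ is a positive integer, because $q=1$ or $L$
is ample on $F'$. Therefore
$$m\eta\,(L^q\cdot F)=L^{q-1}\cdot\operatorname{div}(\sigma|_{F'})
\geq m\,(L^{q-1}\cdot P)\geq m,$$
and $L^q\cdot F\geq1/\eta>\delta/s$. $\Box$

\section{Proofs of Theorem 2 and Theorem 3}

{\bf Proposition 9} {\it Consider a covering family of
$q$-dimensional subvarieties $F$, $1\leq q\leq n-1$, each of which
meets every mobile divisor. If $q=1$, put $N=L\cdot F$. If $q\geq2$,
assume that $L$ is ample and put
$N=(L^q\cdot F)/\min\{1,\eps(L)\}^{q-1}$. Then
$$\lambda_n\leq n(n-q)N.$$}

{\it Proof}. Put $\delta=(n-q)N>0$ and suppose that
$\lambda_n>n\delta$. Then $\lambda_{r+1}-\lambda_r>\delta$ for some
$r$. By Proposition 3 there is a covering $\delta$-family. Choose one
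whose members have the least dimension. By Proposition 5 it defines a
fibration $\pi:X\dashrightarrow Z$ with $\dim Z\geq1$. By Proposition
6 and the choice of $\delta$, a member $F$ through a very general
point lies in the fiber through that point. In particular, the fibers
have codimension $s\leq n-q$.

Take a very general fiber $G$, a very general point $x\in G^o$ and a
member $F$ through $x$. Then $F\subset G$. The mobile divisor
corresponding to a general hyperplane section of $Z$ meets $G$ only
in the indeterminacy locus $I$. It meets $F$ by hypothesis, so $F$
meets $I$. Proposition 8 now gives
$L^q\cdot F>\delta/s\geq N\geq L^q\cdot F$, a contradiction. $\Box$

\medskip
{\it Proof of Theorem 3}. Proposition 9 gives
$\lambda_n\leq n(n-1)\,L\cdot C$, and $\vol(L)\leq\lambda_n^n$ by
Proposition 1. $\Box$

\medskip
To apply Proposition 9 to Seshadri constants, we need a covering
family of low degree.

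\medskip
{\bf Lemma 2 ([EKL, Theorem 3.1])} {\it Let $L$ be ample and let
$\alpha>0$. Suppose that $L^q\cdot F\geq(q\alpha)^q$ for
$1\leq q\leq n$ and all $q$-dimensional subvarieties $F$ through a
very general point. Then $\eps(L)\geq\alpha$.}

\medskip
{\it Proof of Theorem 2}. Write $\eps=\eps(L)$ and
$\bar\eps=\max\{1,\eps\}$. Apply Lemma 2 with $\alpha$ slightly
larger than $\eps$. As degrees are integers, we obtain a covering
family of subvarieties $F$ of some dimension $q$, $1\leq q\leq n$,
with $L^q\cdot F\leq(q\eps)^q$. Put $s=n-q$. We claim that
\begin{equation}\label{deg}
L^n\leq n^{3s}(q\bar\eps)^{q(s+1)}.
\end{equation}
This is clear if $s=0$. If $s\geq1$, Proposition 9 applies, because
every mobile divisor is ample. Here
$L^q\cdot F\leq N\leq(q\bar\eps)^q$, and Proposition 4 gives
\begin{equation}\label{degN}
L^n\leq\binom nq\,N\,(nsN)^s\leq n^{3s}N^{s+1}.
\end{equation}
This proves (\ref{deg}). If $q=1$, then $3s\leq n^2$. If $q\geq2$,
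then $3s+q(s+1)\leq(q+s)^2=n^2$. In both cases
$n^{3s}q^{q(s+1)}\leq n^{n^2}$. Also $q(s+1)\leq(n+1)^2/4$. Hence
$$L^n\leq n^{n^2}\,\bar\eps^{\,(n+1)^2/4}.$$
If $L^n>n^{n^2}$, this forces $\bar\eps>1$, so $\bar\eps=\eps$ and
the first assertion follows.

Let $n=3$. By homogeneity we may assume that $L$ generates the group
of divisors modulo numerical equivalence. If $q=1$, then $N\leq\eps$
and (\ref{degN}) gives $L^3\leq3\eps(6\eps)^2=108\eps^3$. If $q=2$,
then $1\leq L^3\leq L^2\cdot F\leq4\eps^2$, so $\eps\geq1/2$ and
$L^3\leq8\eps^3$. If $q=3$, then $L^3\leq27\eps^3$. $\Box$

\medskip
For the first assertion, the Picard number served only to check the
hypothesis of Proposition 9. So that assertion holds on any
projective manifold whose mobile divisors are all big.

\medskip
{\it Proof of Corollary 1}. In (i), Theorem 2 gives $\eps(L)>2n$.
This implies that $|K_X+L|$ is birational by
[La, Proposition 5.1.19]. In (ii), pass to a covering subfamily with
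$(n-1)$-dimensional base and desingularize its total space. The
ramification formula gives $K_X\cdot C\leq2g-2$, and the inequality
follows from Theorem 3. Canonically polarized manifolds of given
dimension with bounded $K_X^n$ form a bounded family by [KM]. $\Box$

\section{Proof of Theorem 4}

{\bf Definition 3} Put $c:=2\,(n+1)!$ and define
$$\Lambda_1:=d,\qquad\Lambda_{i+1}:=c\,\Lambda_1\cdots\Lambda_i.$$
For $i\geq1$ we have $\Lambda_{i+1}=(cd)^{2^{i-1}}$ and
$\Lambda_{i+1}\geq c\Lambda_i$.

\medskip
{\it Proof of Theorem 4}. Let $r\leq n$ be the largest integer such
that $\lambda_i\leq\Lambda_i$ for $1\leq i\leq r$. Since
$\lambda_1=\eps(L)\leq d$, we have $r\geq1$. If $r=n$, then
$L^n\leq n!\,\Lambda_1\cdots\Lambda_n\leq\Lambda_{n+1}$ by
Proposition 1, and the constant map has the required properties.

Assume that $r<n$, so that $\lambda_{r+1}>\Lambda_{r+1}$. Put
$\delta=(1-1/c)\Lambda_{r+1}$. Then
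$$\max\{d,\lambda_r\}\leq\Lambda_r\leq\delta
\leq\Lambda_{r+1}-\Lambda_r<\lambda_{r+1}-\lambda_r.$$
Let $V$ be the $\delta$-isolated subvariety through a very general
point given by Proposition 3. For $i>r$ we have
$\lambda_i-\lambda_r\geq(1-1/c)\lambda_i$, and $(1-1/c)^n\geq1/2$.
Propositions 1 and 3 therefore give
\begin{equation}\label{fib}
L^r\cdot V\leq2\,n!\,\lambda_1\cdots\lambda_r
\leq\frac{\Lambda_{r+1}}{n+1}\leq\frac{\delta}{n-r}.
\end{equation}
By countability there is a covering $\delta$-family of
$r$-dimensional subvarieties satisfying (\ref{fib}). If a covering
$\delta$-family has members of dimension $r'$, then
$\lambda_{r'+1}>\delta\geq\lambda_r$ by Proposition 5 (i), so
$r'\geq r$. By Proposition 5 (ii), our family thus defines a
fibration $\pi$. Its general fiber $G$ has degree at most
$\Lambda_{r+1}=(cd)^{2^{r-1}}$.

If $G$ met the indeterminacy locus, Proposition 8 with $F=G$ would
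give $L^r\cdot G>\delta/(n-r)$, contrary to (\ref{fib}). So $\pi$ is
almost holomorphic. Finally, $\delta\geq d$, so the assertion about
curves follows from Proposition 6. $\Box$

\bigskip
{\bf References}

\medskip
[AI] Ambro, F., Ito, A.: Successive minima of line bundles. Adv.
Math. {\bf 365} (2020) 107045

[Ba] Balla\"y, F.: Lower bounds for Seshadri constants via successive
minima of line bundles. J. Algebraic Geom. {\bf 32} (2023) 697-714

[Ca] Campana, F.: Une version g\'eom\'etrique g\'en\'eralis\'ee du
th\'eor\`eme du produit de Nadel. Bull. Soc. Math. France {\bf 119}
(1991) 479-493

[EKL] Ein, L., K\"uchle, O., Lazarsfeld, R.: Local positivity of
ample line bundles. J. Diff. Geom. {\bf 42} (1995) 193-219

[Fu] Fulton, W.: {\it Intersection theory.} Second edition, Springer
Verlag, 1998

[HMX] Hacon, C., McKernan, J., Xu, C.: ACC for log canonical
thresholds. Ann. of Math. {\bf 180} (2014) 523-571

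[HLS] Hu, Z., Liu, K., Shen, Y.: Uniform indices and effective Iitaka
fibrations. preprint. arXiv:2612.25064

[Hw] Hwang, J.-M.: A bound on the number of curves of a given degree
through a general point of a projective variety. Compositio Math.
{\bf 141} (2005) 703-712

[HK] Hwang, J.-M., Keum, J.: Seshadri-exceptional foliations. Math.
Annalen {\bf 325} (2003) 287-297

[Ji] Jiang, X.: On the pluricanonical maps of varieties of
intermediate Kodaira dimension. Math. Annalen {\bf 356} (2013)
979-1004. arXiv:1012.3817

[Ka] Kawamata, Y.: Subadjunction of log canonical divisors II. Amer.
J. Math. {\bf 120} (1998) 893-899

[KM] Koll\'ar, J., Matsusaka, T.: Riemann-Roch type inequalities.
Amer. J. Math. {\bf 105} (1983) 229-252

[KMM] Koll\'ar, J., Miyaoka, Y., Mori, S.: Rational curves on Fano
varieties. In {\it Classification of irregular varieties}, Lecture
Notes in Math. {\bf 1515} (1992) 100-105

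[La] Lazarsfeld, R.: {\it Positivity in algebraic geometry I.}
Springer Verlag, 2004

[Mc] McKernan, J.: Boundedness of log terminal Fano pairs of bounded
index. preprint. math.AG/0205214

[Nd] Nadel, A.: The boundedness of degree of Fano varieties with
Picard number one. J. Amer. Math. Soc. {\bf 4} (1991) 681-692

[Na1] Nakamaye, M.: Seshadri constants and the geometry of surfaces.
J. reine angew. Math. {\bf 564} (2003) 205-214

[Na2] Nakamaye, M.: Seshadri constants at very general points. Trans.
Amer. Math. Soc. {\bf 357} (2005) 3285-3297

[St] Steffens, A.: Remarks on Seshadri constants. Math. Z. {\bf 227}
(1998) 505-510

\end{document}
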